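\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]

\newcommand{\RR}{{\bf R}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\hspace*{\fill}Q.E.D.\bigskip}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\title{\bf The Homotopy Dimension of\\ a Complete Manifold with\\ Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{Abstract}
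\end{center}
We prove that a complete noncompact $n$-manifold with nonnegative Ricci curvature is either a flat line bundle over a compact totally geodesic hypersurface or has a Morse exhaustion whose critical points all have index at most $n-2$. Nothing is assumed about its Busemann functions or its volume growth. In the second case the manifold has the homotopy type of a CW complex of dimension at most $n-2$. Its codimension one homology and cohomology therefore vanish for every local coefficient system, and its codimension two integer homology is free.

\section{Introduction}

In this paper we show that, apart from flat line bundles over compact hypersurfaces, every complete noncompact $n$-manifold with nonnegative Ricci curvature is built from handles of index at most $n-2$ (Thm~\ref{ThmA}). We also determine exactly when such a manifold has a strictly mean convex exhaustion function (Thm~\ref{ThmB}). It follows that the codimension one homology vanishes with arbitrary local coefficients and that the codimension two integer homology is free (Cor~\ref{Cor1}). We obtain further restrictions on the end and, in dimension four, on the smooth structure (Cors~\ref{Cor2} and~\ref{Cor3}).

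In 1976, Yau showed that $H_{n-1}(M,\RR)=0$ when $M^n$ is complete and noncompact with $\Ric>0$ [Yau]. In 1993, Shen obtained a much stronger conclusion under the additional hypothesis that the Busemann function is proper: $M$ then has a Morse exhaustion with indices at most $n-2$ [Sh1]. Properness is known for Euclidean volume growth [Sh2] and for linear volume growth [So1]. However, Pan and Wei have shown that it can fail in every dimension $n\ge4$, even when $\Ric>0$ [PaWe].

Without properness, the known conclusions have been homological. After work of Itokawa and Kobayashi [ItKo], Shen and Sormani proved that if $\Ric\ge 0$ and $M$ is not a flat line bundle, then $H_{n-1}(M,G)=0$ [ShSo1]. Here $G$ is any abelian group if $M$ is orientable, and is $\ZZ$ or $\ZZ_2$ if it is not. They deduced that $H_{n-2}(M,\ZZ)$ is torsion free in the orientable case. Their proof rests on the loops to infinity property of [So2]. Related vanishing theorems appear in [CaPe] and, under spectral Ricci bounds, in [CMMR]. In dimension three the topology is completely known ([ScYa], [Liu]; see also [CMS]). In every higher dimension even the fundamental group may be infinitely generated ([BNS], [WuYa]). In dimension four, An and Yoon have recently used Morse exhaustions of index at most two to study contractible manifolds with Euclidean volume growth [AnYo].

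We recover the conclusion of Shen's theorem under the sole hypothesis $\Ric\ge0$. The proof uses mean convex hulls, the heat kernel and sets of finite perimeter. Throughout, manifolds are connected and $n\ge2$. An {\em exhaustion} is a proper function which is bounded below. A {\em flat line bundle} is a product $\Sigma\times\RR$ with $\Sigma$ compact, or its quotient by $(x,t)\mapsto(\iota x,-t)$, where $\iota$ is a free isometric involution of $\Sigma$.

\begin{Thm}\label{ThmA}
Let $M^n$ be a complete noncompact manifold with nonnegative Ricci curvature. Then exactly one of the following holds:

(i) $M$ is a flat line bundle;

(ii) $M$ has a smooth Morse exhaustion all of whose critical points have index at most $n-2$.

In case (ii), $M$ has the homotopy type of a CW complex of dimension at most $n-2$.
\end{Thm}

We call a smooth function {\em strictly mean convex} if its Hessian has positive trace on every tangent hyperplane. We say $M$ has a {\em cylindrical end} if some open subset is isometric to $\Sigma\times(0,\infty)$ with $\Sigma$ a closed connected manifold.

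\begin{Thm}\label{ThmB}
Let $M^n$ be a complete noncompact manifold with nonnegative Ricci curvature. Then $M$ has a smooth strictly mean convex exhaustion if and only if it has no cylindrical end. In particular, it has one whenever $\Ric>0$.
\end{Thm}

The cases fit together as follows.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\multicolumn{3}{|c|}{\bf Complete Noncompact $M^n$ with $\Ric\ge0$}\\
\hline
no cylindrical end & \multicolumn{2}{c|}{a cylindrical end}\\
\hline
trapped sets are bounded & mean convex core & flat line bundle\\
(Props~\ref{PartII}--\ref{PartIV}) & (Prop~\ref{PartV}) & over $N^{n-1}$\\
$\downarrow$&$\downarrow$&$\downarrow$\\
indices $\le n-2$ & indices $\le n-2$ & $M\simeq N$\\
\hline
\end{tabular}
\end{center}

\begin{Cor}\label{Cor1}
Let $M^n$ be complete and noncompact with $\Ric\ge0$, and not a flat line bundle. Then, whether or not $M$ is orientable,
$$H_{n-1}(M,{\cal G})=H^{n-1}(M,{\cal G})=0$$
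for every local system ${\cal G}$ of abelian groups, and $H_{n-2}(M,\ZZ)$ is free abelian.
\end{Cor}

A flat line bundle has the homology of its base, so this contains both theorems of [ShSo1]. It is strictly stronger. Let $D$ be the dyadic solenoid complement discussed in [ShSo2], an increasing union of solid tori with $H_1(D,\ZZ)=\ZZ[1/2]$. For $n\ge5$, the manifold $D\times S^{n-3}$ satisfies all the conclusions of [ShSo1]. Its group $H_{n-2}=\ZZ[1/2]$ is not free, so it has no complete metric with $\Ric\ge0$.

The bound $n-2$ cannot be lowered, as $\RR^2\times S^{n-2}$ shows for $n\ge3$. Moreover, for $n\ge4$ every countable free abelian group occurs as $H_{n-2}(M,\ZZ)$. For $n=4$ take the Ricci flat manifolds of [GiHa] and [AKL], and for $n>4$ multiply them by $S^{n-4}$. We do not know whether properness can also be removed from Shen's theorem on intermediate Ricci curvatures [Sh1].

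The paper has two further sections. The first makes no use of curvature. There we define {\em trapped sets} [Defn~\ref{trapped}], which generalize compact minimal hypersurfaces with boundary in a fixed compact set. We show that a strictly mean convex exhaustion exists if there are no closed trapped sets and the remaining ones stay bounded [Prop~\ref{PartI}]. This part follows the theory of hulls and cores of Harvey and Lawson [HaLa]. See also [Wh] and [AnYo] for such sets, and [Gro] for the relation between mean convex functions and minimal hypersurfaces.

In the second, we bound the trapped sets when $\Ric\ge0$. If they were unbounded, a heat kernel argument would force faster than quadratic volume growth [Prop~\ref{PartIII}]. On the other hand, a trapped set of size $R$ forces the ball of radius $R$ to have volume $O(R^2)$ [Prop~\ref{PartIV}]. These two estimates are the main new ingredients. (Heat kernels have recently been used to bound volume from above under positive scalar curvature [Ge]. Our bound from below uses a different mechanism.) We finish by proving Corollary~\ref{Cor1} and the following two corollaries.

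\begin{Cor}\label{Cor2}
Let $M$ be as in Corollary~\ref{Cor1}. Then $M$ is exhausted by compact sets $K_1\subset K_2\subset\cdots$ with connected complements such that all the maps
$$\pi_1(M)\leftarrow\pi_1(M\setminus K_1)\leftarrow\pi_1(M\setminus K_2)\leftarrow\cdots$$
are onto. That is, the end of $M$ is semistable and carries all of $\pi_1(M)$.
\end{Cor}

\begin{Cor}\label{Cor3}
A complete noncompact $4$-manifold with $\Ric\ge0$ which is not a flat line bundle has a handle decomposition without $3$-handles. Hence uncountably many smoothings of $\RR^4$ admit no complete metric with $\Ric\ge0$.
\end{Cor}

\section{Mean Convexity and Trapped Sets}

In this section $M^n$ is any noncompact Riemannian manifold.

\begin{Def}{\em
A smooth function $f$ is {\em mean convex} at $x$ if $\tr_\Pi\Hess f\ge0$ for every hyperplane $\Pi\subset T_xM$. It is {\em strictly mean convex} at $x$ if all these traces are positive.}
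\end{Def}

Mean convexity is preserved by sums and by composition with smooth nondecreasing convex functions. Strict mean convexity is an open condition. A critical point at which $f$ is strictly mean convex has index at most $n-2$, since the Hessian is not negative definite on any hyperplane.

\begin{Def}\label{trapped}{\em
Let $K$ be a compact set, possibly empty. A compact set $T$ is {\em trapped off} $K$ if no smooth function which is strictly mean convex at a point $y\in T\setminus K$ has a local maximum on $T$ at $y$.}
\end{Def}

If $T$ is trapped off $K$, then so is $T\cup K$, and $T$ is trapped off every larger compact set.

\begin{Lem}\label{hull}
Let $K\subset Q$ be compact. There is a compact set $Z\subset Q$, trapped off $K$, with the following property. For each compact $Y\subset Q\setminus Z$ there is a smooth $\varphi\ge0$ on $M$ which vanishes on $K$, is mean convex on $Q$, and is positive and strictly mean convex on $Y$.
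\end{Lem}

\pf{Proof}
Let ${\cal P}$ be the cone of smooth functions $\varphi\ge0$ on $M$ which vanish on $K$ and are mean convex at each point of $Q$. Let $Z$ consist of the points of $Q$ at which no member of ${\cal P}$ is both positive and strictly mean convex. Then $Z$ is compact, and a finite sum gives the required $\varphi$ for any $Y$.

Suppose $h$ is strictly mean convex at $y\in Z\setminus K$ and has a local maximum $h(y)=0$ on $Z$. Subtract a small multiple of $d(y,\cdot)^2$ from $h$. We can then choose $\delta,\eta>0$ so that $\bar B(y,2\delta)$ misses $K$, $h$ is strictly mean convex on this ball, and $h<-\eta$ on $Z\cap A$, where $A=\bar B(y,2\delta)\setminus B(y,\delta)$. Take $\varphi$ for the set $Y=Q\cap A\cap\{h\ge-\eta\}$.

Let $\chi$ be smooth and convex, zero on $(-\infty,-\eta]$, with $\chi'>0$ elsewhere. Let $\psi\ge0$ be a cutoff function supported in $B(y,2\delta)$ and equal to $1$ on $B(y,\delta)$. Then $\psi\,\chi(h)$ is mean convex on $Q\setminus Y$, so $\psi\,\chi(h)+C\varphi\in{\cal P}$ for large $C$. This function is positive and strictly mean convex at $y$, which contradicts $y\in Z$.
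\qed

\begin{Prop}\label{PartI}
Suppose that no nonempty compact set is trapped off $\emptyset$, and that for each compact $K$ the sets trapped off $K$ all lie in one compact set. Then $M$ has a strictly mean convex Morse exhaustion.
\end{Prop}

\pf{Proof}
Exhaust $M$ by compact sets $K_j$ so that the interior of $K_{j+1}$ contains $K_j$ and every set trapped off $K_j$. Let $Y_j=K_{j+2}\setminus{\rm int}\,K_{j+1}$. By Lemma~\ref{hull} with $K=\emptyset$, there is $\varphi_0\ge0$ which is strictly mean convex on $K_2$. For $j\ge1$ the lemma gives $\varphi_j\ge0$ which vanishes on $K_j$, is mean convex on $K_{j+2}$, and is positive and strictly mean convex on $Y_j$.

Choose $C_j>0$ inductively so that $\varphi_0+\sum_{i\le j}C_i\varphi_i$ is strictly mean convex on $K_{j+2}$ and at least $j$ on $Y_j$. The sum $\varphi_0+\sum C_i\varphi_i$ is locally finite and is a strictly mean convex exhaustion. Such functions form an open set in the strong $C^2$ topology, in which Morse functions are dense.
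\qed

\section{Ricci Curvature and Trapped Sets}

From now on $M^n$ is complete and noncompact with $\Ric\ge0$. Fix $p\in M$ and let $r=d(p,\cdot)$. We write $|E|$ for volume, $V(x,s)=|B(x,s)|$, $V(s)=V(p,s)$, and $d_A$ for the distance to $A$, with $d_\emptyset=\infty$. The Bishop--Gromov inequality is used without comment. Constants $c,C>0$ depend only on $n$ unless we say otherwise.

Let $b_s$ equal $s-d_{\{r\ge s\}}$ on $B(p,s)$ and $r$ elsewhere. These functions are $1$-Lipschitz, and as $s\to\infty$ they decrease to the {\em Busemann function} $b$. We have $|b|\le r$, with $b=r$ along rays from $p$. From each point $x$ there is a ray $\gamma$ with $b(\gamma(t))=b(x)+t$. Hence $|\nabla b|=1$ almost everywhere and, by Laplacian comparison, $\Delta b\ge0$ weakly.

We will prove four propositions.

\begin{Prop}\label{PartII}
Suppose $M$ has no cylindrical end. Then no nonempty compact set is trapped off $\emptyset$. If $T$ contains $K=\bar B(p,r_0)$ and is trapped off $K$, then $T$ is connected and $b\le r_0$ on $T$.
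\end{Prop}

\begin{Prop}\label{PartIII}
Suppose $M$ has no cylindrical end and that, for some $r_0>0$, the set $\{b\le r_0\}$ has an unbounded connected subset containing $p$. Then:

(i) there are $c_1,R_0>0$, depending on $M$ and $p$, such that $V(R)\ge c_1(R/s)^2V(s)$ whenever $R\ge R_0$ and $0<s\le R$;

(ii) $V(R)/R^2\to\infty$ as $R\to\infty$.
\end{Prop}

\begin{Prop}\label{PartIV}
There is $C_1=C_1(n)$ with the following property. Let $T$ contain $K=\bar B(p,r_0)$ and be trapped off $K$, and suppose $R=\max_Tr\ge4r_0+4$. If $L\ge8$ and $V(LR)\ge C_1LV(R)$, then
$$V(R)\le C\,L^2\,V(r_0+3)\,R^2.$$
\end{Prop}

\begin{Prop}\label{PartV}
If $M$ has a cylindrical end and is not a flat line bundle, then $M$ is diffeomorphic to the interior of a compact domain $W\subset M$, and this interior has a strictly mean convex Morse exhaustion.
\end{Prop}

\pf{Proof of Theorems~\ref{ThmA} and~\ref{ThmB}}
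A strictly mean convex function cannot have a maximum on a closed totally geodesic hypersurface. So a manifold with a cylindrical end has no such function.

Suppose $M$ has no cylindrical end. We verify the hypotheses of Proposition~\ref{PartI}. The first is part of Proposition~\ref{PartII}. If the second fails, there are a ball $K=\bar B(p,r_0)$ and sets $T_j\supset K$ trapped off $K$ with $R_j=\max_{T_j}r\to\infty$. By Proposition~\ref{PartII}, their union is an unbounded connected subset of $\{b\le r_0\}$. Let $L=\max(8,C_1/c_1)$. Proposition~\ref{PartIII}(i) gives $V(LR_j)\ge C_1LV(R_j)$ for large $j$. Then $V(R_j)/R_j^2$ is bounded by Proposition~\ref{PartIV}, contradicting Proposition~\ref{PartIII}(ii). This proves Theorem~\ref{ThmB}.

Together with Proposition~\ref{PartV}, this shows that (i) or (ii) of Theorem~\ref{ThmA} holds. The statement on homotopy type is [Mi1, Thm 3.5]. The cases exclude each other because a flat line bundle has $H_{n-1}(M,\ZZ_2)=\ZZ_2$.
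\qed

The proofs of the propositions use a version of Laplacian comparison for sets with no regularity. Say that a closed set $A$ satisfies $(*_\mu)$ at $y\in A$ if
$$\tr_{(\nabla h)^\perp}\Hess h(y)\le\mu$$
for every smooth $h$ which has $|\nabla h(y)|=1$ and a local maximum on $A$ at $y$. If this trace is positive, then $e^{\lambda h}$ is strictly mean convex at $y$ for large $\lambda$. So a set $T$ trapped off $K$ satisfies $(*_0)$ on $T\setminus K$.

\begin{Lem}\label{comp}
Suppose $x\notin A$ has a nearest point $y\in A$ at which $(*_\mu)$ holds. Then $\Delta\varphi(x)\le\mu$ for every smooth $\varphi$ with $\varphi\le d_A$ near $x$ and $\varphi(x)=d_A(x)$. If this hypothesis holds at each point of an open set, then $\Delta d_A\le\mu$ weakly on that set. In particular, if $T$ is trapped off $K$, then
\begin{equation}\label{super}
\Delta d_T\le0\quad\mbox{weakly on }\{0<d_T<d_K\}.
\end{equation}
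\end{Lem}

\pf{Proof}
Let $\gamma:[0,\ell]\to M$ be a minimal geodesic from $y$ to $x$. Since $\varphi\le\ell/2+d(\gamma(\ell/2),\cdot)$ near $x$, with equality at $x$, we have $\nabla\varphi(x)=\gamma'(\ell)$ and $\Hess\varphi(\gamma'(\ell),\gamma'(\ell))\le0$.

Write a point near $y$ as $z=\exp_y(v+\tau\gamma'(0))$ with $v\perp\gamma'(0)$, and let $v(t)$ be the parallel field along $\gamma$ with $v(0)=v$. The curve
$$t\mapsto\exp_{\gamma(t)}\big(v(t)+(1-t/\ell)\tau\gamma'(t)\big)$$
joins $z$ to $\exp_xv(\ell)$. Let $\Lambda(z)$ be its length, and set $h(z)=\varphi(\exp_xv(\ell))-\Lambda(z)$. Then $h\le0$ on $A$, $h(y)=0$ and $\nabla h(y)=\gamma'(0)$. By the second variation formula,
$$\mu\ \ge\ \tr_{\gamma'(0)^\perp}\Hess h\ =\ \tr_{\gamma'(\ell)^\perp}\Hess\varphi+\int_0^\ell\Ric(\gamma',\gamma')\ \ge\ \Delta\varphi(x).$$

The function $d_A$ is locally semiconcave off $A$. So it has a second order Taylor expansion almost everywhere, and the singular part of $\Delta d_A$ is nonpositive. The weak inequality follows.
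\qed

Note that a weak inequality on an open set may be tested against any compactly supported Lipschitz $\zeta\ge0$ which vanishes outside that set. One uses $(\zeta-\delta)_+$ and lets $\delta\to0$.

\pf{Proof of Proposition~\ref{PartII}}
The argument is that of [ChGl] and [Ka]. Let $T\ne\emptyset$ be trapped off a compact set $K\subset T$, and let $m=\max_Tb$. We claim that $b=m$ somewhere on $K$.

Suppose not. We have $b-d_T\le m$ on $M$. The set $S=\{x\notin T: b(x)-d_T(x)=m\}$ is nonempty, since it contains the open ray issuing from a maximum point of $b|_T$. If $x\in S$, then $b=m$ at every point of $T$ nearest to $x$, so $d_T(x)<d_K(x)$. By (\ref{super}), $b-d_T$ is subharmonic near $x$, and hence constant near $x$. So $S$ is open and closed in $M\setminus T$.

On $S$ the function $d_T=b-m$ is both subharmonic and superharmonic. It is therefore smooth, and Bochner's formula gives $\Hess d_T=0$. Its gradient flow identifies $S$ isometrically with $(S\cap\{d_T=1\})\times(0,\infty)$, whose first factor is compact. This gives a cylindrical end, and the claim follows.

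In particular $K\neq\emptyset$, which is the first assertion. If $K=\bar B(p,r_0)$, then $m\le r_0$. If $T$ were disconnected, it would have a nonempty open and closed subset missing $K$, and that subset would be trapped off $\emptyset$.
\qed

\pf{Proof of Proposition~\ref{PartIII}}

\step{Step 1. Large spheres are wide.}
By the Splitting Theorem [ChGl], a manifold with $\Ric\ge0$ and two or more ends is a product $\Sigma\times\RR$ with $\Sigma$ compact. So $M$ has one end. Let $U$ be the unbounded component of $M\setminus\bar B(p,R)$. Then $M\setminus U$ is compact and $\partial U\subset\{r=R\}$.

We claim that $\partial U$ is connected. This is the double cover argument behind [ShSo1]. Suppose $\partial U=A\sqcup A'$, with both sets compact and nonempty. Let $N$ be a neighborhood of $A$ missing $A'$, so that $N\setminus A=(N\cap U)\sqcup(N\setminus\bar U)$. Glue the trivial double covers of $N$ and $M\setminus A$, exchanging the sheets over $N\cap U$ only. A loop which passes from $B(p,R)$ to $U$ near $A$ and returns near $A'$ exchanges the sheets, so the cover is connected. It contains two disjoint copies of $U$, so it has at least two ends and splits. Then $U$ contains a cylindrical end, a contradiction.

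Any ray from $p$ meets $\partial U$ at a point where $b=R$. By hypothesis, $\partial U$ also contains a point $x_R$ with $b(x_R)\le r_0$. So $\partial U$ is a connected subset of $\{r=R\}$ of diameter at least $R-r_0$.

\step{Step 2. Many small balls have small volume.}
We claim there are $c_0,R_0>0$ such that, for $R\ge R_0$ and $0<\sigma\le R$, the set
$$G(R,\sigma)=\{y\in B(x_R,R/10):\ V(y,\sigma)\le c_0^{-1}(\sigma/R)^2V(R)\}$$
has volume at least $c_0V(R)$.

Suppose this fails for $c_0=1/j$ with $R_j\ge j$ and $\sigma_j\le R_j$. A subsequence of $(M,R_j^{-1}d,p)$ converges to a space $(X,p_\infty)$, with $x_{R_j}\to x_\infty$. By Step 1, the unit sphere about $p_\infty$ contains a nontrivial continuum. So $X$ is not a line, half line, circle or interval. By [KiLa, Thm 1.1], these are the only such limit spaces having a point at which all tangent cones are $\RR$. Points at which all tangent cones are the same $\RR^k$ are dense [ChCo2, I, Thm 2.1]. Hence some $z\in B(x_\infty,1/20)$ has tangent cone $\RR^k$ with $k\ge2$.

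Balls close to Euclidean balls carry harmonic splitting maps ([ChCo1]; see [ChNa, Lemma 1.21]). Thus for any $\eps>0$ there are $\delta\in(0,1/100)$ and $z_j\to z$ with the following property for large $j$. After rescaling $M$ so that $\delta R_j=1$, there is a harmonic map $u=(u_1,u_2)$ on $B=B(z_j,2)$ with $|\nabla u_i|\le2$ and
$$\int_B\Big(\sum_{i,l}|\ip{\nabla u_i}{\nabla u_l}-\delta_{il}|^2+|\Hess u|^2\Big)\le\eps|B|.$$
Let $J=|\nabla u_1|^2|\nabla u_2|^2-\ip{\nabla u_1}{\nabla u_2}^2\le16$. Fix $\eps=\eps(n)$ so small that $\int_{B(z_j,1)}J\ge c|B|$.

We now push $J$ forward by $u$, in the spirit of [ChCo2, III]. Let
$$X_1=|\nabla u_2|^2\nabla u_1-\ip{\nabla u_1}{\nabla u_2}\nabla u_2,$$
and define $X_2$ symmetrically. Then $X_i(u_l)=J\delta_{il}$, $|X_i|\le C$ and $|\dv X_i|\le C|\Hess u|$. Let $\varphi\ge 0$ be a $2$-Lipschitz cutoff supported in $\bar B(z_j,3/2)$ and equal to $1$ on $B(z_j,1)$. Let $\nu=u_*(\varphi J\,d{\rm vol})/|B|$. For $\eta\in C_c^1(\RR^2)$,
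$$\Big|\int\partial_i\eta\,d\nu\Big|=\frac1{|B|}\Big|\int_B\eta(u)\dv(\varphi X_i)\Big|\le C\sup|\eta|.$$
So $\nu$ has a density of total variation at most $C$. By the Sobolev inequality in $\RR^2$, this density has $L^2$ norm at most $C$. Thus $\nu(A)\le C|A|^{1/2}$ for Borel sets $A\subset\RR^2$.

Suppose $\sigma_j\le1/4$ in the rescaled metric, and let
$$Y=\{y\in B(z_j,1):V(y,\sigma_j)>\Lambda\sigma_j^2|B|\}.$$
A maximal $2\sigma_j$-separated subset of $Y$ has at most $1/(\Lambda\sigma_j^2)$ points. So $u(Y)$ is covered by discs of radius $6\sigma_j$ with total area at most $C/\Lambda$, and $\int_YJ\le C\Lambda^{-1/2}|B|$. For a large $\Lambda=\Lambda(n)$ we conclude that
$$|B(z_j,1)\setminus Y|\ge c|B|\ge c(n,\delta)V(R_j).$$
On $B(z_j,1)\setminus Y$ we have $V(y,\sigma_j)\le C(n,\delta)(\sigma_j/R_j)^2V(R_j)$. If $\sigma_j>1/4$, the same bound holds on all of $B(z_j,1)$, because $V(y,\sigma_j)\le V(3R_j)$. Either way we have a contradiction for large $j$.

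\step{Step 3. Proof of (i).}
Let $k_t(x,y)$ be the heat kernel of $\partial_t-\Delta$ and $P_t$ the heat semigroup. We have $P_t1=1$, $|\nabla P_tf|\le P_t|\nabla f|$ and $\int k_t(x,y)d(x,y)^2dy\le2nt$. We also need three standard results. The first is the Li--Yau estimate [LiYa],
\begin{equation}\label{LY}
\frac{c\,e^{-d(x,y)^2/3t}}{V(x,\sqrt t)}\le k_t(x,y)\le\frac{C\,e^{-d(x,y)^2/5t}}{V(x,\sqrt t)}.
\end{equation}
The second is the log-Harnack inequality $P_t(\log f)(y)\le\log P_tf(p)+r(y)^2/4t$ for $f$ bounded between positive constants ([Wa], [BGL]). Applied to truncations of $k_t(y,\cdot)/k_t(p,\cdot)$, it gives
\begin{equation}\label{KL}
\int k_t(y,z)\log\frac{k_t(y,z)}{k_t(p,z)}\,dz\le\frac{r(y)^2}{4t}.
\end{equation}
The third is the integral maximum principle [Gri, Thm 12.1]: if $\psi$ is locally Lipschitz and $\partial_t\psi+|\nabla\psi|^2\le0$, then $\int(P_tf)^2e^{2\psi}$ is nonincreasing in $t$ for $f\in L^2$.

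Define
$$\Psi(a,t)=\max_{0\le v\le1}(va-v^2t).$$
This equals $0$ for $a\le0$, $a^2/4t$ for $0\le a\le2t$, and $a-t$ for $a\ge2t$. It is $C^1$ and satisfies $\partial_t\Psi+(\partial_a\Psi)^2=0$. So for every $1$-Lipschitz function $\beta$,
$$I_\beta(t)=\int k_t(p,\cdot)^2e^{2\Psi(\beta,t)}$$
is nonincreasing. By (\ref{LY}), $I_r(1)\le C/V(1)$.

Given $R\ge R_0$ and $s\le R$, let $G=G(R,\sqrt{sR})$ and rescale the metric so that $s=1$. Then $R\ge1$, $G\subset B(p,2R)$, and
\begin{equation}\label{good}
|G|\ge c_0V(R),\qquad V(y,\sqrt R)\le c_0^{-1}V(R)/R\quad\mbox{for }y\in G.
\end{equation}
For the rest of this proof, constants may depend on $c_0$. We will use the heat kernel at time $R$, at points whose distance from $p$ is comparable to $R$. Set
$$\psi=\Psi(r,R),\qquad\Theta=k_R(p,\cdot)\,e^\psi,\qquad D=P_R\psi-\psi .$$

Let $y\in G$, so that $\psi(y)=r(y)^2/4R$. Jensen's inequality, (\ref{KL}) and (\ref{LY}) give
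\begin{align}
\tfrac12\log P_R(\Theta^2)(y)&\ge\int k_R(y,z)\log k_R(p,z)\,dz+P_R\psi(y)\nonumber\\
&\ge\int k_R(y,z)\log k_R(y,z)\,dz+D(y)\nonumber\\
&\ge-\log V(y,\sqrt R)-C+D(y).\label{jensen}
\end{align}

We next bound $D$ from below on half of $G$. Laplacian comparison gives $\Delta\psi\le n/2R$ weakly, so $D\le n/2$. Let $\varphi=\min(1,(3-r/R)_+)$. Since $|\nabla\psi|\le1$,
$$\int\varphi D=-\int_0^R\!\!\int\ip{\nabla P_t\varphi}{\nabla\psi}\,dt\ge-R\int|\nabla\varphi|\ge-V(3R).$$
Hence the nonnegative function $n/2-D$ has integral at most $CV(R)$ over $B(p,2R)$. It follows that $D\ge-C$ on a subset of $G$ of volume at least $|G|/2$. Now (\ref{good}) and (\ref{jensen}) yield
\begin{equation}\label{mass}
\int\Theta^2\,P_R1_G=\int_GP_R(\Theta^2)\ge c\,V(R)\Big(\frac R{V(R)}\Big)^2=\frac{cR^2}{V(R)}.
\end{equation}
The left side is at most $\int\Theta^2=I_r(R)\le I_r(1)\le C/V(1)$. So $V(R)\ge cR^2V(1)$, which is (i) after scaling back.

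\step{Step 4. Proof of (ii).}
Take $s=1$ in Step 3, so that no rescaling occurs. We show that the left side of (\ref{mass}) tends to zero as $R\to\infty$. Let $I_\infty=\lim_{t\to\infty}I_r(t)$.

For $\rho>0$, the functions $b_\rho$ and $r$ agree outside $B(p,\rho)$. So $\Psi(b_\rho,t)\ge\Psi(r,t)-\rho^2/4t$, and for $t\ge R$,
$$I_{b_\rho}(R)\ge I_{b_\rho}(t)\ge e^{-\rho^2/2t}I_r(t).$$
Letting $t\to\infty$ and then $\rho\to\infty$, we get $I_b(R)\ge I_\infty$ by dominated convergence.

Let $B'=B(x_R,R/5)$. For large $R$ we have $r\ge4R/5$ and $b\le2R/5$ on $B'$, so $\Psi(r,R)-\Psi(b,R)\ge1$ there. Since $b\le r$ everywhere,
$$\int_{B'}\Theta^2\le2\big(I_r(R)-I_b(R)\big)\le2\big(I_r(R)-I_\infty\big).$$
Points outside $B'$ are at distance at least $R/10$ from $G$, so $P_R1_G\le200n/R$ there by Chebyshev's inequality. Thus (\ref{mass}) gives
$$\frac{cR^2}{V(R)}\le2\big(I_r(R)-I_\infty\big)+\frac{200n}{R}\,I_r(1)\longrightarrow0.$$
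\qed

\pf{Proof of Proposition~\ref{PartIV}}
We enclose two neighborhoods of $T$ by bubbles of constant mean curvature $\mu$ and compare their energies as $\mu$ varies. Bubbles of prescribed mean curvature are a standard tool, used for instance in [Gro]. We need only basic facts about sets of finite perimeter [Mag] and no regularity theory.

\step{Step 1. Sets surrounding $T$ have large boundary.}
Let $f\ge0$ be Lipschitz and supported in $\bar B(p,S)$. Testing $\Delta b\ge0$ against $(b+S)f$ gives
\begin{equation}\label{dir}
\int f\le2S\int|\nabla f|.
\end{equation}
The same holds with any center. Combine this with the local Sobolev inequality
$$\|f\|_{n/(n-1)}\le C\,S\,V(x,S)^{-1/n}\big(\|\nabla f\|_1+S^{-1}\|f\|_1\big)$$
for $f$ supported in $B(x,S)$ [SC, \S3.3]. For $E\subset B(x,S)$ we obtain
\begin{equation}\label{iso}
|E|\le2S\Per(E),\qquad|E|^{1-1/n}\le C\,S\,V(x,S)^{-1/n}\Per(E).
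\end{equation}

Now let $f$ be Lipschitz and supported in $B(p,LR)$, with $0\le f\le1$ and $f=1$ on $T$. We claim that
\begin{equation}\label{area}
\int|\nabla f|\ge a:=\frac{c\,V(R)}{LR}.
\end{equation}
Choose $x\in T$ with $r(x)=R$, and let $\varphi=(R/2-d(x,\cdot)-2d_T)_+$. On $\{\varphi>0\}\setminus T$ we have $d_T<R/4<d_K$ and $\ip{\nabla d_T}{\nabla\varphi}\le-1$ almost everywhere. Testing (\ref{super}) against $\varphi(1-f)$ gives
$$\int_{\{\varphi>0\}}(1-f)\le\frac R2\int|\nabla f|.$$
Since $\{\varphi>0\}\supset B(x,R/6)$, adding (\ref{dir}) gives $V(x,R/6)\le(2L+1)R\int|\nabla f|$. This proves (\ref{area}).

\step{Step 2. The bubbles.}
Let $\lambda=1/(4LR)$ and $O_i=\{d_T\le i\}\subset B(p,2R)$ for $i=1,2$. For $0\le\mu\le\lambda$ set
$$m_i(\mu)=\min\{\Per(E)-\mu|E|:\ O_i\subset E\subset B(p,LR)\},$$
with inclusions understood up to null sets. Minimizers exist by compactness in $BV$. Let $E$ be one. By (\ref{iso}), $\Per(E)-\mu|E|\ge|E|/(4LR)$. By the coarea formula, some ball $B(p,t)$ with $2R\le t\le3R$ has perimeter at most $V(3R)/R$. Therefore
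\begin{equation}\label{small}
|E|\le CL\,V(R).
\end{equation}

Let $\bar E$ be the closed set of points $x$ with $v(t):=|E\cap B(x,t)|>0$ for all $t>0$. Suppose $x\in\bar E$, $S\le LR$, and $B(x,S)$ misses $O_i$. For almost every $t<S$, comparison with $E\setminus B(x,t)$ gives
$$\Per(E\cap B(x,t))\le2v'(t)+\mu v(t).$$
By the first inequality in (\ref{iso}), the last term is at most half of the left side. The second inequality then gives $v^{1-1/n}\le CSV(x,S)^{-1/n}v'$. Integrating,
\begin{equation}\label{dens}
|E\cap B(x,S)|\ge c\,V(x,S).
\end{equation}
If some $x\in\bar E$ had $r(x)\ge LR/2$, we could take $S=LR/4$ and get $|E|\ge cV(LR)$. We choose $C_1$ so large that this contradicts (\ref{small}). Hence $\bar E\subset B(p,LR/2)$.

In fact (\ref{dens}) holds, with a smaller $c$, for all $x\in\bar E$ and $S\le1$. For either $B(x,S/2)$ misses $O_i$, or $B(x,S)$ contains a ball of radius $S/4$ lying in $O_i$. So $|\bar E\setminus E|=0$ by Lebesgue's density theorem. From now on we replace each minimizer by its closed representative $\bar E$, which contains $O_i$. Minimizers have two further properties.

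\smallskip
(a) {\em There are locally Lipschitz $f_j:M\to[0,1]$ with $f_j=1$ on $E$, $f_j\to1_E$ in $L^1$, and $\int|\nabla f_j|\to\Per(E)$.}

Indeed, $w_j=P_{1/j}1_E$ converges to $1_E$ in $L^1$ and has $\int|\nabla w_j|\le\Per(E)$. By (\ref{dens}) and (\ref{LY}), $w_j\ge\theta$ on $E$ for some $\theta=\theta(n)\in(0,1)$. Write $w_j=\theta f_j+(1-\theta)g_j$ with $f_j=\min(1,w_j/\theta)$. Both $f_j$ and $g_j$ converge to $1_E$, and $|\nabla w_j|=\theta|\nabla f_j|+(1-\theta)|\nabla g_j|$. Lower semicontinuity of the total variation gives (a).

\smallskip
(b) {\em $E$ satisfies $(*_\mu)$ at each $y\in E\setminus O_i$.}

Suppose $h$ violates $(*_\mu)$, with $h(y)=0$. Subtracting $d(y,\cdot)^4$, we may assume its maximum on $E$ is strict. The unit field $\xi=\nabla h/|\nabla h|$ has $\dv\xi>\mu$ on a small ball $B$ about $y$ which misses $O_i$. For small $\eps>0$, the set $E'=E\cap B\cap\{h>-\eps\}$ has positive volume and compact closure in $B$. For almost every such $\eps$, the divergence theorem gives
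$$\Per(E)-\Per(E\setminus E')\ge\int_{E'}\dv\xi>\mu|E'|.$$
This contradicts minimality.

\step{Step 3. Enlarging a bubble.}
Let $F$ be any of these minimizers and let $A\subset F$ be compact and nonempty. Suppose $q$ is bounded and $\Delta d_A\le q$ weakly on $\{d_A<t'\}\setminus F$. We claim that for $0<t<t'$,
\begin{equation}\label{calib}
\Per(F\cup\{d_A\le t\})\le\Per(F)+\int_{\{d_A\le t\}\setminus F}q.
\end{equation}
Take $f_j$ for $F$ as in (a). For $0<\eps<t'-t$, let $\eta$ be the function of $d_A$ which is $1$ for $d_A\le t$, is $0$ for $d_A\ge t+\eps$, and is linear in between. Testing against $(1-f_j)\eta$ gives
$$\int(1-f_j)|\nabla\eta|\le\int\eta|\nabla f_j|+\int q\,(1-f_j)\eta.$$
So the function $w=1-(1-f_j)(1-\eta)$ satisfies
$$\int|\nabla w|\le\int(1-\eta)|\nabla f_j|+\int(1-f_j)|\nabla\eta|\le\int|\nabla f_j|+\int q\,(1-f_j)\eta.$$
Letting $j\to\infty$ and then $\eps\to0$ proves (\ref{calib}).

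As a first application, let $F$ be a minimizer for $m_1(0)$, and take $A=T$, $t=2$, $t'=3$. On $\{1<d_T<3\}$ we have $\Delta d_T\le n-1$ by Laplacian comparison. Outside $\bar B(p,r_0+3)$ we have $\Delta d_T\le0$ on this set, by (\ref{super}). Hence
\begin{equation}\label{gap}
m_2(0)\le m_1(0)+(n-1)V(r_0+3).
\end{equation}

\step{Step 4. The two bubbles stay a unit distance apart.}
Let $0\le\mu<\mu'\le\lambda$, and let $E$ and $F$ be minimizers for $m_1(\mu)$ and $m_2(\mu')$. We claim that
\begin{equation}\label{apart}
|F|\ge|E|+a.
\end{equation}
Compare $E$ with $E\cap F$ and $F$ with $E\cup F$, and add the two inequalities. Since $\Per(E\cap F)+\Per(E\cup F)\le\Per(E)+\Per(F)$, we get $(\mu'-\mu)|E\setminus F|\le0$. So $E\subset F$.

Suppose $x\notin F$ and $d_E(x)<1$. Since $x\notin O_2$, no point of $E$ nearest to $x$ lies in $O_1$. By (b) and Lemma~\ref{comp}, $\Delta d_E\le\mu$ weakly on $\{d_E<1\}\setminus F$. For $t<1$, the set $F\cup\{d_E\le t\}$ is a competitor for $F$. Minimality and (\ref{calib}) give
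$$(\mu'-\mu)\,|\{d_E\le t\}\setminus F|\le0.$$
So $F$ contains $\{d_E<1\}$ up to a null set. Applying (\ref{area}) to $f=(1-d_E)_+$ gives $|\{0<d_E<1\}|\ge a$, which proves (\ref{apart}).

\step{Step 5. Conclusion.}
Each $m_i$ is concave and Lipschitz on $[0,\lambda]$. Where it is differentiable, $-m_i'(\mu)$ is the volume of any minimizer. So (\ref{apart}) gives $-m_2'(\mu)\ge-m_1'(\mu-\eps)+a$ for each $\eps\in(0,\lambda)$ and almost every $\mu\in(\eps,\lambda)$. Integrating and letting $\eps\to0$,
$$m_2(0)-m_2(\lambda)\ge m_1(0)-m_1(\lambda)+\lambda a.$$
But $m_2(\lambda)\ge m_1(\lambda)$, because $O_1\subset O_2$. By (\ref{gap}),
$$\frac{c\,V(R)}{4L^2R^2}=\lambda a\le m_2(0)-m_1(0)\le(n-1)V(r_0+3).$$
\qed

\pf{Proof of Proposition~\ref{PartV}}
Since $M$ is not a flat line bundle, it has one end [ChGl]. Extend the geodesics $\{x\}\times(0,\infty)$ of the cylindrical end to obtain a smooth map $\Phi:\Sigma\times\RR\to M$. This map is not an isometric embedding, as it would then be onto. After translating $t$, we may assume that $(0,\infty)$ is the largest interval $(t_0,\infty)$ over which $\Phi$ is an isometric embedding. By continuity, $\Phi$ is a local diffeomorphism near $\Sigma\times\{0\}$ and immerses $\Sigma\times\{0\}$ totally geodesically. The image of $\Sigma\times\{0\}$ misses that of $\Sigma\times(0,\infty)$, since otherwise $\Phi$ would not be injective on the latter.

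Suppose $\Phi(x,0)=\Phi(x',0)$ with $x\ne x'$. The two one-sided collars are disjoint, so their normals are opposite. Hence $x'$ is unique, and the two totally geodesic sheets coincide nearby. The set of such $x$ is therefore open and closed, so it is all of $\Sigma$. Then $\iota x=x'$ is a free isometric involution with $\Phi(x,-t)=\Phi(\iota x,t)$, and $M$ is a flat line bundle. This has been excluded. So $\Phi$ embeds $\Sigma\times(-\eps,\infty)$ for some $\eps>0$.

For $-\eps<t<0$, the Riccati equation shows that the slice $\Sigma\times\{t\}$ has mean curvature
$$H_t=\int_t^0\big(|{\rm II}|^2+\Ric(\partial_t,\partial_t)\big)\ge0$$
with respect to $\partial_t$. If $H_t\equiv0$ for all such $t$, the product structure would extend. So some slice has $H_t\not\equiv0$, and the zero set $Z$ of $H_t$ is a proper closed subset of it. Choose a function $w$ on this slice with $-\Delta w>0$ on $Z$. The first variation of $H_t$ in the direction $w\partial_t$ is $-\Delta w-(|{\rm II}|^2+\Ric(\partial_t,\partial_t))w$, which equals $-\Delta w$ on $Z$. So the graph of a small positive multiple of $w$ has positive mean curvature. It bounds a compact domain $W$ whose interior is diffeomorphic to $M$.

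Handle decompositions of such domains go back to Sha [Sha] and Wu [Wu]. We include the short argument. Let $\sigma$ be the signed distance to $\partial W$, negative in $W$. Suppose a nonempty compact $T\subset W$ is trapped off $\emptyset$, and let $\ell$ be its distance from $\partial W$. If $\ell=0$, then $h=\sigma$ violates $(*_0)$. If $\ell>0$, then $\ell+\sigma$ touches $d_T$ from below at a point of $\partial W$, where $\Delta\sigma>0$. This contradicts Lemma~\ref{comp}. So Lemma~\ref{hull} gives a function $\varphi$ which is strictly mean convex on $W$.

For large $\lambda$, the function $e^{\lambda\sigma}$ is mean convex in a collar of $\partial W$. Let $\chi$ be a smooth nondecreasing convex function on $(0,1)$ which vanishes except near $1$ and tends to $\infty$ at $1$. Then $\varphi+\chi(e^{\lambda\sigma})$ is a strictly mean convex exhaustion of the interior of $W$. A small perturbation makes it Morse.
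\qed

\pf{Proof of Corollary~\ref{Cor1}}
By Theorem~\ref{ThmA}, $M$ is homotopy equivalent to a CW complex with no cells above dimension $n-2$. So its homology and cohomology vanish above that degree for all local coefficients. Also $H_{n-2}(M,\ZZ)$ is the group of cellular $(n-2)$-cycles, which is a subgroup of a free abelian group.
\qed

\pf{Proof of Corollary~\ref{Cor2}}
Let $f$ be the Morse exhaustion of Theorem~\ref{ThmA}. Every critical point of $-f$ has index at least $2$. So for regular values $s<t$, the set $\{f\ge s\}$ is obtained from $\{f\ge t\}$, up to homotopy, by attaching cells of dimension at least $2$. The inclusion is therefore bijective on components and onto on fundamental groups. This includes the case $s<\min f$, where $\{f\ge s\}=M$. Take $K_j=\{f\le t_j\}$ for regular values $t_j\uparrow\infty$.
\qed

\pf{Proof of Corollary~\ref{Cor3}}
The Morse exhaustion of Theorem~\ref{ThmA} gives a handle decomposition with indices at most $2$. Taylor has shown that there are uncountably many smoothings of $\RR^4$ for which every handle decomposition contains $3$-handles [Ta]. They are contractible, so none of them is a flat line bundle.
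\qed

\end{document}
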